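\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\D{\mathbb{D}}
\def\E{\mathbb{E}}
\def\Pb{\mathbb{P}}
\def\fk{\mathfrak{k}}
\def\cE{\mathcal{E}}
\def\cM{\mathcal{M}}
\def\cV{\mathcal{V}}
\def\Gr{\mathsf{G}}
\def\la{\lambda}
\def\ga{\gamma}
\def\ep{\varepsilon}
\def\p{\partial}
\def\db{\bar\partial}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{mainthm}{Theorem \ref{thm:main}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

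\title[K-Stability of Moduli of $G$-Bundles]{K-Stability of the Moduli Space of $G$-Bundles\\ on a General Curve of Large Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
The components of the moduli space of semistable principal $G$-bundles on a curve are Fano varieties, nearly always singular. We prove that for every semisimple group $G$ they are K-stable, and so carry K\"ahler--Einstein metrics, when the curve is general of large genus. The same holds for vector bundles of any rank with any fixed determinant. As a consequence these moduli spaces have canonical irreducible limits when the curve degenerates. The proof rests on the commutation relations of the loop algebra, which force a large spectral gap on the moduli space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $G$ be a semisimple algebraic group over $\C$ and let $C$ be a smooth projective curve of genus $g$. Each component of the moduli space $M_G(C)$ of semistable $G$-bundles is a Fano variety. This paper concerns two questions about these varieties: whether they have K\"ahler--Einstein metrics, and whether they have a preferred limit when $C$ degenerates.

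The second question arises because bundles on a singular curve do not form a complete moduli problem. Solis \cite{So1,So2} completed the stack of bundles in a one parameter degeneration by means of a wonderful embedding of the loop group, and Balaji \cite{Bal} constructed degenerations using torsors on semistable curves. The boundary of the wonderful embedding has one component for each vertex of the Weyl alcove. It is natural to ask for a single irreducible limit, determined by the varieties $M_G(C)$ alone. Both questions have a positive answer once these varieties are known to be K-stable.

We first recall what is known, and then state the result and explain where the loop group enters.

\subsection{K-stability}
A K-stable Fano variety has a K\"ahler--Einstein metric, and K-polystable Fano varieties of fixed dimension and volume have a projective moduli space, the K-moduli space; see \cite{LXZ} and the survey \cite{XZ}. Deciding whether a given variety of large dimension is K-stable remains difficult.

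Let $SU_C(r,L)$ be the moduli space of semistable vector bundles of rank $r$ and determinant $L$. Xu and Zhuang \cite[Problem 9]{XZ} ask for a proof that it is K-stable. Keller \cite{Kel} proved this by degeneration for $r=2$, $\deg L$ odd and $C$ general. Cheltsov and Ross \cite{CR} recently extended his theorem to every curve of genus at least $3$. Their proof uses the action of the $2$-torsion of the Jacobian, which has no counterpart for a group such as $E_8$.

\subsection{Moduli of $G$-bundles}
We treat all groups and all topological types at once. Write $\cM_g$ for the moduli space of curves.

\begin{mainthm}
Let $G$ be a semisimple group and let $r\ge 2$. For all sufficiently large $g$ there is a dense Zariski open subset $\cM_g^\circ\subset\cM_g$ with the following properties.
\begin{itemize}
\item[(a)] For $C\in\cM^\circ_g$, every component of $M_G(C)$ is K-stable and has a K\"ahler--Einstein metric.
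\item[(b)] The same is true of $SU_C(r,L)$ for every line bundle $L$.
\item[(c)] Each of these families defines a morphism from $\cM_g^\circ$ to a projective K-moduli space. For a family of curves over $\C((t))$ lying in $\cM_g^\circ$, the corresponding family of moduli spaces extends, after a finite base change, with a K-polystable Fano variety as special fiber. This special fiber is unique.
\end{itemize}
\end{mainthm}

The proof gives a sufficient condition on the hyperbolic metric of $C$ (theorem \ref{thm:sparse}). It also applies to explicit curves, namely congruence Shimura curves of large level (proposition \ref{p:shimura}).

The theorem does not settle the whole of \cite[Problem 9]{XZ}. The bound on $g$ depends on $G$ and $r$ and is not made explicit, special curves such as hyperelliptic ones are not covered, and we do not identify the limits in (c).

\subsection{Loop groups and the spectral gap}
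Let $K$ be a compact form of $G$ and let $X$ be a component of $M_G(C)$. Then $X$ is a space of flat $K$-connections and has a natural $L^2$ K\"ahler metric. If $C$ is replaced by a disc, $X$ is replaced by the flag variety $LK/K$ of the loop group. Freed \cite{Freed} showed that the natural metric on $LK/K$ is K\"ahler--Einstein.

A hyperbolic surface without short geodesics looks like a disc around each point, so one expects $X$ to be nearly K\"ahler--Einstein. We prove this in an $L^2$ sense. It would not be enough by itself, because the dimension of $X$ tends to infinity with $g$, the space $X$ is singular, and the model $LK/K$ has many automorphisms.

The second ingredient is that the loop algebra acts approximately on the moduli space of connections framed at a point. The bracket of the Fourier modes $N$ and $-N$ is a constant loop, which rotates the framing. Each $N$ therefore contributes a multiple of $1/N$ to the energy of a section of the adjoint bundle. Since $\sum 1/N$ diverges, bounded functions of bounded energy on $X$ are almost constant.

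We show that these two properties imply K-stability, with constants that do not depend on the dimension (theorem \ref{thm:crit}). The argument uses Berndtsson's convexity theorem \cite{Bern} in the manner of Berman \cite{Berman}, and the rays of Ross and Witt Nystr\"om \cite{RWN}. A different relation between eigenvalue gaps and K\"ahler--Einstein metrics is given in \cite{GPS}. The commutator estimate is modeled on the usual lower bound for a magnetic Laplacian \cite{AHS}. Heat kernel estimates for determinants on surfaces of large genus appear in \cite{Naud}.

\subsection{Summary}
Section \ref{s:crit} proves the criterion for K-stability and does not mention bundles. Section \ref{s:flat} introduces sparse sequences of curves and shows that their moduli spaces are nearly K\"ahler--Einstein. Section \ref{s:loop} proves the spectral gap. Section \ref{s:curves} produces sparse curves in every large genus and proves theorem \ref{thm:main}. An index of notation is given at the end.

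\section{A Criterion for K-Stability}\label{s:crit}
The main result of this section is theorem \ref{thm:crit}. All implied constants in this section are absolute.

\subsection{Definitions}
A {\it Fano variety} is a normal projective variety $X$ with klt singularities and $-K_X$ ample. Let $n=\dim X$. Let $\pi\colon Y\to X$ be a resolution and $E\subset Y$ a prime divisor, with log discrepancy $A_X(E)$. Let $Z\ge0$ be a random variable with
\[
\Pb(Z\ge\la)=v(\la):=\frac{\vol(-\pi^*K_X-\la E)}{\vol(-K_X)}\qquad(\la\ge0).
\]
Write $S(E)$ for its mean and $\sigma(E)$ for its standard deviation. By the valuative criterion \cite{Fuj,Li}, $X$ is K-stable if $A_X(E)>S(E)$ for all $E$.

The variable $Z$ is the first coordinate of a uniformly distributed point of an Okounkov body \cite{LM}. So it has a log-concave density and $\sigma(E)>0$. By \cite[5.5, 5.7]{LV}, the density of $\hat Z=(Z-S(E))/\sigma(E)$ is at most $1$ and $\hat Z$ has exponential tails. This gives
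\begin{equation}\label{eq:logconc}
\E\,\hat Z_+\ge \tfrac18,\qquad \Pb(|\hat Z|\ge s)\le e^{1-s},
\end{equation}
where $x_+=\max(x,0)$.

\begin{definition}
A Hermitian metric on $-K_X$ is {\it admissible} if its local potentials are bounded, its curvature $\omega$ is a positive current, and $\omega$ is a smooth K\"ahler form on a smooth Zariski open set $X^0$ whose complement has codimension at least $2$.
\end{definition}

An admissible metric defines two probability measures, neither of which charges $X-X^0$. The first, $dV$, is proportional to $\omega^n$. The second, $\mu$, is proportional to $i^{n^2}\Omega\wedge\bar\Omega/|\Omega|^2$, where $\Omega$ is a local generator of $K_X$. The metric is K\"ahler--Einstein exactly when $\mu=dV$. Norms and variances refer to $dV$ unless we indicate otherwise.

Let $\theta=\pi^*\omega$. For a $\theta$-psh function $\phi$ put $\theta_\phi=\theta+i\p\db\phi$, and let $\MA(\phi)$ be the non-pluripolar product $\theta_\phi^n$, normalized so that $\MA(0)=dV$. We use the standard properties of these products (comparison principle, plurifine locality, integration by parts) from \cite{BEGZ}. The Monge--Amp\`ere energy $\cE$ of bounded $\theta$-psh functions is normalized by $\cE(0)=0$. It satisfies
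\begin{equation}\label{eq:concave}
\int(\phi-\psi)\MA(\phi)\le\cE(\phi)-\cE(\psi)\le\int(\phi-\psi)\MA(\psi).
\end{equation}

\subsection{The criterion}
\begin{thm}\label{thm:crit}
There is an absolute constant $\ep>0$ with the following property. Suppose a Fano variety $X$ has an admissible metric such that
\begin{itemize}
\item[(a)] $\|d\mu/dV-1\|_2^2\le\ep$;
\item[(b)] $\Var(f)\le\ep\,(\|\nabla f\|_2^2+\|f\|_\infty^2)$ for all bounded real $f\in H^1(X^0)$.
\end{itemize}
Then $A_X(E)-S(E)\ge\sigma(E)/100$ for every prime divisor $E$ over $X$. In particular $X$ is K-stable.
\end{thm}

We need two lemmas. The first is the only place where (b) is used.

\begin{lemma}\label{l:energy}
Assume (b) holds for some $\ep\le 1$. Let $\rho$ be measurable with $\frac12\le\rho\le\frac32$ and $\int\rho\,dV=1$. Then every bounded $\theta$-psh function $\phi$ satisfies
\[
\cE(\phi)\le\int\phi\rho\,dV+O\big(\sqrt\ep\,(1+\|\phi\|_2)\big).
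\]
\end{lemma}
\begin{proof}
The measure $\rho\,dV$ is non-pluripolar, so the equation $\MA(\psi)=e^\psi\rho\,dV$ has a solution $\psi$ of full mass \cite[\S4]{DDL}. The density $e^\psi\rho$ is greater than $1$ on $\{\psi>\log2\}$ and less than $1$ on $\{\psi<-\log2\}$. The comparison principle, applied to $\psi$ and a constant, shows that both sets have measure zero. Hence $|\psi|\le\log2$.

The mixed Monge--Amp\`ere inequality \cite{Din} gives $\theta_\psi\wedge\theta^{n-1}\ge(e^\psi\rho)^{1/n}\theta^n$. Since $n(1-x^{1/n})\le-\log x$, we get
\[
n(\theta-\theta_\psi)\wedge\theta^{n-1}\le(\log4)\,\theta^n.
\]
Multiply by $\psi+\log2$, which lies in $[0,\log4]$, and integrate by parts. The result is $\frac12\|\nabla\psi\|_2^2\le(\log4)^2$, a bound independent of $n$. By (b), $\Var(\psi)\le5\ep$. As $\int e^\psi\rho\,dV=\int\rho\,dV$, the mean of $\psi$ is $O(\sqrt\ep)$, and so $\|\psi\|_2=O(\sqrt\ep)$. Now \eqref{eq:concave} gives
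\[
\cE(\phi)\le\cE(\psi)+\int(\phi-\psi)\MA(\psi)\le\int\psi\,dV+\int(\phi-\psi)e^\psi\rho\,dV,
\]
and the lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

The second lemma is a finite version of the construction in \cite{RWN}.

\begin{lemma}\label{l:ray}
Let $0=\la_0<\dots<\la_N$ with $v(\la_N)>0$. There are bounded $\theta$-psh functions $\phi_t$, $t\ge0$, and a measurable function $w\colon Y\to\{\la_0,\dots,\la_N\}$ such that
\begin{itemize}
\item[(a)] $tw\le\phi_t\le t\la_N$, and $dV(w\ge\la_j)\ge v(\la_j)$ for all $j$;
\item[(b)] $\cE(\phi_t)\ge t\sum_{j=1}^N(\la_j-\la_{j-1})v(\la_j)$;
\item[(c)] $\int e^{-\phi_t}d\mu\ge e^{-tA_X(E)}$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\psi_j$ be the largest $\theta$-psh function with $\psi_j\le0$ and $\theta_{\psi_j}\ge2\pi\la_j[E]$. Thus $\psi_0=0$. The current $\theta_{\psi_j}-2\pi\la_j[E]$ has minimal singularities in its class, so $\MA(\psi_j)$ has mass $v(\la_j)$. The function $\psi_j$ is the envelope of its own singularity type below $0$. By \cite[Theorem 3.8]{DDL} it follows that
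\[
\MA(\psi_j)\le 1_{D_j}\,dV,\qquad D_j=\{\psi_j=0\}.
\]
Put $\phi_t=\max_j(\psi_j+t\la_j)$ and $w(x)=\max\{\la_j:x\in D_j\}$. Then (a) holds.

For (b) let $t>0$ and $\phi^{j}=\max_{i\le j}(\psi_i+t\la_i)$. On $D_j$ we have $\phi^j-\phi^{j-1}\ge t(\la_j-\la_{j-1})$. So $D_j$ lies in the plurifine open set $\{\psi_j+t\la_j>\phi^{j-1}\}$, on which $\MA(\phi^j)=\MA(\psi_j)$. By \eqref{eq:concave},
\[
\cE(\phi^j)-\cE(\phi^{j-1})\ge t(\la_j-\la_{j-1})v(\la_j).
\]
Summing over $j$ gives (b).

For (c), the function $(x,\tau)\mapsto\phi_{\mathrm{Re}\,\tau}(x)$ is $\theta$-psh in both variables jointly. By Berndtsson's theorem (\cite{Bern}, and \cite[Appendix C]{BBEGZ} for klt varieties), $\ell(t)=-\log\int e^{-\phi_t}d\mu$ is convex. Let $z$ be a local equation of $E$ at a general point. Near that point $\psi_j\le\la_j\log|z|^2+\mathrm{const}$, and $\mu$ is comparable to $|z|^{2A_X(E)-2}$ times Lebesgue measure. Integrating over $|z|^2\le e^{-t}$ gives $\ell(t)\le tA_X(E)+\mathrm{const}$. Since $\ell$ is convex and $\ell(0)=0$, the constant can be dropped.
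\end{proof}

\begin{proof}[Proof of theorem \ref{thm:crit}]
Write $S,\sigma$ for $S(E),\sigma(E)$. Apply lemma \ref{l:ray} to all the numbers $\la_j=j\sigma/100$ with $\la_j\le S+6\sigma$ and $v(\la_j)>0$. Let $Z'$ be the largest $\la_j$ which is at most $Z$. Then $Z'\ge\min(Z,S+6\sigma)-\sigma/100$ almost surely, so by \eqref{eq:logconc}
\[
\E(Z-Z')\le(e^{-5}+\tfrac1{100})\sigma\le\sigma/48 .
\]
The sum in lemma \ref{l:ray}(b) is $\E Z'$, and $w$ stochastically dominates $Z'$.

For $0<t\le\frac14$ put $u=(w-S)/\sigma$ and $\Phi=\phi_{t/\sigma}-tS/\sigma$. We obtain
\[
tu\le\Phi\le6t,\qquad\cE(\Phi)\ge-\frac t{48},\qquad\int u_+\,dV\ge\frac5{48},\qquad dV(u\le-s)\le e^{2-s}.
\]
Let $m=\int\Phi\,dV$. The first and last of these bounds give
\begin{equation}\label{eq:taylor}
\|\Phi\|_2=O(t),\qquad\|e^{-\Phi}\|_2=O(1),\qquad\int e^{-\Phi}dV\le1-m+O(t^2).
\end{equation}
Let $B=\{\Phi>m\}$ and $\rho=1-\frac12\big(1_B-dV(B)\big)$. Then
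\[
\int\Phi\rho\,dV=m-\frac12\int(\Phi-m)_+\,dV\le m+\frac{m_+}2-\frac{5t}{96}.
\]
Lemma \ref{l:energy} gives $m+m_+/2\ge t/32-O(\sqrt\ep)$, and hence $m\ge t/48-O(\sqrt\ep)$. By lemma \ref{l:ray}(c), hypothesis (a) and \eqref{eq:taylor},
\[
e^{-t(A_X(E)-S)/\sigma}\le\int e^{-\Phi}d\mu\le1-\frac t{48}+O(t^2)+O(\sqrt\ep).
\]
Choose first $t$ and then $\ep$ so that the right side is at most $e^{-t/100}$.
\end{proof}

\subsection{The Poincar\'e inequality for $\mu$}
To check the hypotheses of the theorem we will use the following standard fact, which needs no curvature bound.

\begin{lemma}\label{l:horm}
For any admissible metric and any bounded real $f\in H^1_{loc}(X^0)$,
\[
\Var_\mu(f)\le\int|\nabla f|^2d\mu .
\]
If moreover $\int f\,d\mu=0$ and $|\nabla f|\le L\le1$, then $1\le\int e^fd\mu\le e^{L^2}$.
\end{lemma}
\begin{proof}
The quasi-projective manifold $X^0$ carries a complete K\"ahler metric. Regard functions as $(n,0)$-forms with values in $-K_X$, whose curvature is $\omega$. H\"ormander's estimate \cite[VIII.6.1]{Dem} gives $f'$ with $\db f'=\db f$ and $\int|f'|^2d\mu\le\int|\db f|^2d\mu$. The holomorphic function $f-f'$ extends to $X$ and is constant. This proves the first claim.

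For the second, put $M(s)=\int e^{sf}d\mu$. Applying the first claim to $e^{sf/2}$ gives $(1-s^2L^2/4)M(s)\le M(s/2)^2$. Iterating, $M(1)\le\prod_{k\ge0}(1-L^2/4^{k+1})^{-2^k}\le e^{L^2}$. The lower bound is Jensen's inequality.
\end{proof}

\section{Flat Bundles on Sparse Curves}\label{s:flat}
In this section we verify hypothesis (a) of theorem \ref{thm:crit}; see proposition \ref{p:ricci}.

\subsection{Preliminaries on the moduli space}\label{ss:prelim}
Until section \ref{ss:main}, $G$ is simple and simply connected and $g\ge4$. Let $K$ be a maximal compact subgroup, with Lie algebra $\fk$, and fix $\zeta$ in its center $Z(K)$. Put
\[
R=\Big\{(a_i,b_i)\in K^{2g}:\prod_{i=1}^g[a_i,b_i]=\zeta\Big\},\qquad X=R/K .
\]
This is the space of flat connections $A$ on a fixed $K/Z(K)$-bundle over $C$, modulo the gauge transformations that lift to $K$. For $\zeta=1$ it is $M_G(C)$. For $G=SL_r$ it is $SU_C(r,L)$, with $\deg L$ determined modulo $r$ by $\zeta$.

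Let $R^s\subset R$ be the manifold of points with finite stabilizer. Then $X^s=R^s/K$ is an orbifold. Let $X^0\subset X^s$ be the locus where the stabilizer is $Z(K)$.

Give $C=\Gamma\backslash\D$ its hyperbolic metric, where $\D$ is the Poincar\'e disc. Forms on $C$ take values in the adjoint bundle, $d$ means $d_A$, and $\Delta_A=d^*d$ acts on sections. The tangent space to $X^s$ at $A$ is the space of harmonic $1$-forms. The $L^2$ metric is K\"ahler and the complex structure is given by the Hodge star \cite{AB}. We use three known facts.

\begin{itemize}
\item[(M1)] $X$ is a normal projective variety, and $X^0$ is a smooth open subset whose complement has codimension at least $2$. On $X^0$ the canonical bundle is the determinant of cohomology of the adjoint bundle. A negative power of this determinant descends to an ample line bundle on $X$. See \cite{Ram,Fal,KN,BLS}.
\item[(M2)] The Quillen metric on $K_{X^0}$ is $|\cdot|^2_{L^2}/\det\Delta_A$, up to a constant. The curvature of the dual metric is the K\"ahler form $\omega$ of the $L^2$ metric, for a normalization of the inner product on $\fk$ that does not depend on $C$. See \cite{Qui,ZT,ADW}. Thus
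\begin{equation}\label{eq:quillen}
d\mu=\mathrm{const}\cdot\det\Delta_A\ dV .
\end{equation}
\item[(M3)] Lift $dV$ to a $K$-invariant measure on $R$. The distribution of $(a_1,b_1,a_2,b_2)$ has density proportional to
\[
\sum_W(\dim W)^{5-2g}\,\chi_W\big(\zeta^{-1}[a_1,b_1][a_2,b_2]\big)
\]
with respect to Haar measure, where $W$ runs over the irreducible representations of $K$. See \cite{Wit,AMW}. This density tends to $1$ uniformly as $g\to\infty$.
\end{itemize}

The Quillen metric is defined and continuous over the space of all connections, reducible or not. A local generator of a power of $K_X$ pulls back to a nowhere vanishing section of the corresponding power of the determinant line. Since $R$ is compact, the metric in (M2) has bounded local potentials on all of $X$. So it is admissible. As $\det\Delta_A$ is bounded, the measure \eqref{eq:quillen} is finite. This says that $X$ is klt, so $X$ is a Fano variety.

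\subsection{Sparse curves}
Let $k_t$ be the heat kernel of $\D$. For $x\in C$ with lift $\tilde x$ put
\[
e_t(x)=\sum_{\ga\in\Gamma-\{1\}}k_t(\tilde x,\ga\tilde x),\qquad e(x)=\int_1^{T+1}e_t(x)\,dt,\qquad T=(\log g)^8 .
\]
The function $e$ is a weighted count of the noncontractible loops at $x$. Write $\la_1(C)$ for the first nonzero eigenvalue of the Laplacian and $\sys(C)$ for the length of the shortest closed geodesic.

\begin{definition}\label{d:sparse}
A sequence of curves is {\it sparse} if $\la_1(C)\ge\eta$ for some fixed $\eta>0$, $\sys(C)\to\infty$, and $\|e\|_{L^2(C)}\to0$.
\end{definition}

Integrals over $C$ use the area measure, of total mass $4\pi(g-1)$. For the rest of this section and in the next we fix a sparse sequence and omit its index. Necessarily $g\to\infty$. Limits are taken along the sequence, and implied constants do not depend on the member of the sequence, on $A$, or on points of $C$.

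Let $H_t$ be the heat kernel of $C$ and $H^A_t$ the kernel of $e^{-t\Delta_A}$. If $\varrho$ is the adjoint holonomy of $A$, then
\begin{equation}\label{eq:images}
H^A_t(x,x')=\sum_{\ga\in\Gamma}k_t(\tilde x,\ga\tilde x')\varrho(\ga).
\end{equation}
Since $H_1(x,x)$ is bounded, the spectral expansion of $H_t$ gives
\begin{equation}\label{eq:decay}
|H^A_t(x,x')|\le H_t(x,x')\lesssim e^{-\eta t}+g^{-1}\qquad(t\ge1).
\end{equation}
The same bound holds for $e_t$. For fixed $t$ we have $\sup e_t\to0$, because $\sys(C)\to\infty$. By dominated convergence $\sup e\to0$.

Away from the diagonal, $k_t$ extended by zero to $t\le0$ is a nonnegative solution of the heat equation. Interior estimates and the parabolic Harnack inequality therefore give, for derivatives of order $j\le2$ in the two variables,
\begin{equation}\label{eq:harnack}
\sum_{\ga\ne1}|\nabla^jk_t(\tilde x,\ga\tilde x')|\lesssim e_{t+1}(x)\qquad\big(t>0,\ \mathrm{dist}(\tilde x,\tilde x')\le2\big).
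\end{equation}

Write $D_a$ for the derivative with respect to $A$ in the direction $a$. Then
\[
D_a\Tr e^{-t\Delta_A}=-2t\Tr(\ad_a^*\,d\,e^{-t\Delta_A}).
\]
The term $\ga=1$ of \eqref{eq:images} contributes nothing to the right side, since the gradient of $k_t$ vanishes on the diagonal. So \eqref{eq:harnack} gives
\begin{equation}\label{eq:dtrace}
|D_a\Tr e^{-t\Delta_A}|\lesssim t\int_C|a|\,e_{t+1}.
\end{equation}

\subsection{Almost reducible connections}
Our estimates fail near the reducible connections, so we show that these have a small neighborhood. Let $\la(A)$ be the lowest eigenvalue of $\Delta_A$.

\begin{lemma}\label{l:red}
$dV\big(\la(A)\le(\log g)^{-4}\big)\to0$.
\end{lemma}
\begin{proof}
We find many small graphs on $C$ along which the holonomy is unlikely to be almost reducible.

Take the Delaunay decomposition of a maximal $\frac14$-separated subset of $C$. Its edges have length at most $1$, there are at most $Dg$ of them for an absolute constant $D$, and their $2$-neighborhoods have bounded overlap. Choose a subgraph $\mathcal G$ consisting of a spanning tree and $2g$ further edges, such that $H_1(\mathcal G,\mathbb F_2)\to H_1(C,\mathbb F_2)$ is an isomorphism. Every cycle in $\mathcal G$ has length at least $\sys(C)$, so we may assume that it has more than $2D$ edges.

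We claim that any subgraph of $\mathcal G$ with first Betti number $b_1\ge g$ contains a connected subgraph with $b_1=2$ and $O(\log g)$ edges. Pick a vertex that is not isolated, and let $N_j$ be the number of edges in the ball of radius $j$ about it. For some $1\le j=O(\log g)$ we have $N_{j+1}\le(1+\frac1{2D})N_j$. Remove this ball together with the edges leaving it, and repeat until no edge is left. At most $g/2$ edges leave a ball, so the Betti numbers of the balls add up to at least $g/2$. Fewer than $g/2$ balls contain a cycle, so some ball has $b_1\ge2$. In that ball take two edges outside a tree of shortest paths, and join their ends to the center within the tree. This proves the claim.

Deleting the edges of such a subgraph lowers $b_1$ by $O(\log g)$. We therefore obtain edge-disjoint connected subgraphs $\Theta_1,\dots,\Theta_m$ of $\mathcal G$ with $m\gtrsim g/\log g$, each with $b_1=2$ and $O(\log g)$ edges. Let $k_{j1},k_{j2}$ be the holonomies of the two evident generators of $\pi_1(\Theta_j)$, and put
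\[
\delta_j(A)=\min_{\xi\in\fk,\ |\xi|=1}\ \max_{i=1,2}|\Ad(k_{ji})\xi-\xi| .
\]
The homology of $\Theta_j$ injects into that of $C$. So a regular neighborhood of $\Theta_j$ is a one-holed torus or a pair of pants, and its complement is connected. For a suitable standard presentation of $\pi_1(C)$, the group $\pi_1(\Theta_j)$ is thus generated by $a_1,b_1$ or by $a_1,a_2$. By (M3), the pair $(\Ad k_{j1},\Ad k_{j2})$ has, up to conjugation, bounded density with respect to Haar measure. Almost every pair of elements of $K$ fixes no nonzero vector of $\fk$. Hence for any constant $c$ we have $dV(\delta_j\le c/\log g)\to0$, uniformly in $j$.

Now suppose $\Delta_As=\la s$ with $\la\le(\log g)^{-4}$, and let $|s|^2$ have average $1$. Let $\bar s$ be the average of $|s|$. Since $|d|s||\le|ds|$ and $\la_1(C)\ge\eta$,
\[
\int_C|ds|^2+(|s|-\bar s)^2\lesssim\la g,\qquad\bar s=1-O(\la).
\]
For at least half of the indices $j$, the same integral over the $2$-neighborhood of $\Theta_j$ is $O((\log g)^{-3})$. For these $j$, interior estimates for the eigenform $ds$ give $|s|\ge\frac12$ on $\Theta_j$. With the Cauchy--Schwarz inequality they also give $\int_{\Theta_j}|ds|\lesssim1/\log g$. Thus $\delta_j(A)\lesssim1/\log g$ for at least half of the $j$. By Markov's inequality the measure of this event tends to $0$.
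\end{proof}

Put $T_0=(\log g)^6$ and define
\[
F(A)=\Tr e^{-T_0\Delta_A},\qquad U=\{F<\tfrac12\}\subset X^s .
\]
On $U$ we have
\begin{equation}\label{eq:tail}
\Tr e^{-t\Delta_A}\le2^{-t/T_0}\qquad(t\ge T_0).
\end{equation}
As $T/T_0=(\log g)^2$, on $U$ the times $t\ge T$ will contribute less than any power of $1/g$.

\begin{lemma}\label{l:cutoff}
There is $\chi\in C_c^\infty(U)$ with $0\le\chi\le1$, $dV(\chi\ne1)\to0$ and $\sup|\nabla\chi|\to0$.
\end{lemma}
\begin{proof}
We have $F\le e^{-(T_0-1)\la(A)}\Tr e^{-\Delta_A}\lesssim g\,e^{-(T_0-1)\la(A)}$. So $F\to0$ in measure by lemma \ref{l:red}. By \eqref{eq:decay} and \eqref{eq:dtrace}, $|\nabla F|\lesssim T_0g^{-1/2}$. Take for $\chi$ a fixed smooth function of $F$, equal to $1$ for $F\le\frac18$ and to $0$ for $F\ge\frac14$. Its support is compact because $F$ is continuous on $X$.
\end{proof}

\subsection{The Ricci potential}
\begin{prop}\label{p:ricci}
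$\|d\mu/dV-1\|_2\to0$. Moreover there is a bounded smooth function $h$ on $X^s$ such that
\[
\int h\,d\mu=0,\qquad\sup|\nabla h|\to0,\qquad d\mu/dV\le e^{h+o(1)} .
\]
\end{prop}
\begin{proof}
Let $\vartheta_t(A)$ be the part of $\Tr e^{-t\Delta_A}$ coming from the terms $\ga\ne1$ in \eqref{eq:images}. The remaining part is independent of $A$. By \eqref{eq:quillen} and the definition of the regularized determinant, $d\mu/dV=e^{c+h-h'}$, where $c$ is a constant and
\[
h=\mathrm{const}-\int_0^T\vartheta_t\frac{dt}t,\qquad h'=\int_T^\infty\Tr e^{-t\Delta_A}\frac{dt}t\ge0 .
\]
Choose the constant in $h$ so that $\int h\,d\mu=0$. By \eqref{eq:dtrace}, $|\nabla h|\lesssim\|e\|_{L^2(C)}\to0$. So $\int e^{\pm h}d\mu\to1$ by lemma \ref{l:horm}.

By \eqref{eq:tail} and lemma \ref{l:cutoff}, $\int e^{-h'}dV\to1$. Since $\int e^{-h}d\mu=e^c\int e^{-h'}dV$, we get $c\to0$. Finally
\[
1+\|d\mu/dV-1\|_2^2=\int\frac{d\mu}{dV}\,d\mu\le e^c\int e^hd\mu\to1.\qedhere
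\]
\end{proof}

\section{The Loop Algebra and the Spectral Gap}\label{s:loop}
We keep the sparse sequence of the last section. The aim of this section is to verify hypothesis (b) of theorem \ref{thm:crit}.

\begin{thm}\label{thm:gap}
For every $\ep>0$, all but finitely many members of a sparse sequence satisfy
\[
\Var(f)\le\ep\,(\|\nabla f\|_2^2+\|f\|_\infty^2)
\]
for all bounded real $f\in H^1(X^0)$.
\end{thm}
The proof is given at the end of the section.

\subsection{Comparison with the disc}
For $A\in U$ let $\Gr=\Delta_A^{-1}$. The orthogonal projection onto harmonic $1$-forms is
\begin{equation}\label{eq:P}
P=1-d\,\Gr\,d^*-*\,d\,\Gr\,d^**^{-1}.
\end{equation}
Let $\Gr_\infty$ and $P_\infty$ be the same operators for the trivial $\fk$-bundle on $\D$. They are bounded on $L^2$.

Choose any $y\in C$ and $A\in U$ for each member of the sequence. Identify the ball of radius $\sys(C)/2$ about $y$ with a ball about $0\in\D$, and trivialize the adjoint bundle on it by parallel transport from $y$. A sequence of forms on the curves $C$ {\it converges strongly} to an $L^2$ form on $\D$ if it converges in $L^2_{loc}$ and its $L^2$ norms converge to the norm of the limit. Since $y$ and $A$ are arbitrary, all the limits below are uniform in $y\in C$ and $A\in U$.

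\begin{lemma}\label{l:disc}\noindent
\begin{itemize}
\item[(a)] If $w\in C_c^\infty(\D,\fk)$, then $\Gr w\to\Gr_\infty w$ and $d\Gr w\to d\Gr_\infty w$ strongly.
\item[(b)] The kernel $\Gr(\cdot,y)$ converges strongly to $\Gr_\infty(\cdot,0)$.
\item[(c)] If $\beta\to\beta_\infty$ strongly, then $P\beta\to P_\infty\beta_\infty$ strongly.
\item[(d)] Let $(a_k)$ be an orthonormal basis of the harmonic $1$-forms. For $\mathrm{dist}(x,x')\le2$ put $B(x,x')=\sum_k[a_k(x),a_k(x')]$, using parallel transport to take the bracket. Then $|B(x,x')|\lesssim e(x)+g^{-1}$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $w$ be either as in (a) or a point mass at $y$, and write $\Gr w=\int_0^\infty e^{-t\Delta_A}w\,dt$. By \eqref{eq:images} and the Gaussian decay of $k_t$, the integral over any fixed interval $[0,\tau]$ converges strongly to the corresponding integral on $\D$. By \eqref{eq:decay} at time $2t$,
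\[
\|e^{-t\Delta_A}w\|_2\lesssim_w e^{-\eta t}+g^{-1/2}\qquad(t\ge1).
\]
Use this for $t\le T$ and \eqref{eq:tail} for $t\ge T$. The integral over $[\tau,\infty)$ then has norm $O_w(e^{-\eta\tau})+o(1)$. This proves (b) and the first half of (a).

The forms $d\Gr w$ converge locally by elliptic estimates, and $\|d\Gr w\|_2^2=\langle\Gr w,w\rangle$ converges to the right limit. This completes (a). By \eqref{eq:P}, (c) holds for a fixed smooth form of compact support. It follows in general because $\|P\|\le1$.

For (d), the kernel of $P$ is $\sum_ka_k(x)\otimes a_k(x')$. By \eqref{eq:P}, off the diagonal it is a combination of mixed second derivatives of $\int_0^\infty H^A_t(x,x')\,dt$. For $t\le T$, the term $\ga=1$ of \eqref{eq:images} is a multiple of the identity of $\fk$, which the bracket $\fk\otimes\fk\to\fk$ kills. The other terms contribute $O(e(x))$ by \eqref{eq:harnack}. For $t\ge T$, write $e^{-t\Delta_A}=e^{-\Delta_A}e^{-(t-2)\Delta_A}e^{-\Delta_A}$ and use \eqref{eq:tail}; the contribution is $O(g^{-1})$. The bound extends to the diagonal by continuity.
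\end{proof}

\subsection{Currents on the framed moduli space}
Fix $y\in C$. We identify $R^s$ with the space of irreducible flat connections modulo the gauge transformations that are trivial at $y$, and give it the lift of $dV$. A tangent vector is represented by a closed $1$-form $a+d\xi$ with $a$ harmonic. We call $a$ its {\it horizontal part} and $\xi(y)\in\fk$ its {\it vertical part}. On horizontal fields, the Levi-Civita connection of $X^s$ is $\nabla_a=PD_a$.

For $1$-forms $a,b$ put $[a\cdot b]=[a_1,b_1]+[a_2,b_2]$, where the components are taken in an orthonormal frame of $C$. If $W$ is a horizontal vector field, differentiating the equations $dW=d^*W=0$ gives
\begin{equation}\label{eq:var}
d(D_aW)=-[a\wedge W],\qquad d^*(D_aW)=[a\cdot W].
\end{equation}
Hence the Lie bracket $D_WW'-D_{W'}W$ of two horizontal fields has vertical part
\begin{equation}\label{eq:vert}
2\,\big(\Gr[W\cdot W']\big)(y).
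\end{equation}

Let $\beta$ be a smooth $\fk$-valued $1$-form on $\D$ supported within distance $1$ of $0$. Parallel transport from $y$ turns it into a form $\beta_A$ on $C$. Then
\[
J_\beta(A)=P\beta_A
\]
is a smooth horizontal vector field on $R^s$.

For $N\ge1$ let $u_{N,1}$ and $u_{N,2}$ be the real and imaginary parts of $z^N/\sqrt{\pi N}$. The forms $du_{N,j}$ are an orthonormal basis of the real $L^2$ harmonic forms on $\D$. Choose a radial bump function $\kappa_N$, supported within distance $1$ of $0$, with $\int\kappa_N|du_{N,j}|^2=1$. The form $\kappa_Ndu_{N,j}$ is orthogonal to the other basis elements, so its harmonic projection is $du_{N,j}$. For $\xi\in\fk$ let $J^\xi_{N,j}$ be the field $J_\beta$ with $\beta=\xi\,\kappa_Ndu_{N,j}$. These fields play the role of the Fourier modes in the loop algebra.

\begin{lemma}\label{l:currents}
For fixed indices and fixed $\xi,\xi'\in\fk$, the following hold uniformly in $y$ and over $U$.
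\begin{itemize}
\item[(a)] $\langle J^\xi_{N,j},J^{\xi'}_{N',j'}\rangle\to\langle\xi,\xi'\rangle\,\delta_{NN'}\delta_{jj'}$.
\item[(b)] $\dv J^\xi_{N,j}\to0$.
\item[(c)] The horizontal part of $\sum_{j=1}^2[J^\xi_{N,j},J^{\xi'}_{N,j}]$ tends to $0$ in norm, and its vertical part tends to $\frac1{\pi N}[\xi,\xi']$.
\end{itemize}
\end{lemma}
\begin{proof}
By lemma \ref{l:disc}(c), $J^\xi_{N,j}\to\xi\,du_{N,j}$ strongly. This gives (a). These forms are harmonic, so they are also uniformly bounded on $C$ and converge smoothly on compact sets.

Next we differentiate $J_\beta$. For a harmonic form $a$, let $I_a$ be its primitive near $y$ with $I_a(y)=0$. The variation of the parallel frame gives $D_a\beta_A=-[I_a,\beta]$. When we differentiate \eqref{eq:P} and apply $P$, only the variations of the leftmost operators $d$ survive, because $Pd=P*d=0$. Therefore
\begin{equation}\label{eq:nablaJ}
\nabla_aJ_\beta=-P\big([I_a,\beta]+[a,p]+*[a,q]\big),\qquad p=\Gr d^*\beta,\quad q=\Gr d^**^{-1}\beta .
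\end{equation}

The divergence of $J_\beta$ is $\sum_k\langle\nabla_{a_k}J_\beta,a_k\rangle$. We use the invariance of the inner product on $\fk$ to treat the three terms of \eqref{eq:nablaJ}. The first pairs $\beta$ with $\sum_k[a_k,I_{a_k}]$, which is the integral of $B(x,\cdot)$ from $y$ to $x$. It contributes $O(\sup e+g^{-1})$ by lemma \ref{l:disc}(d). The second contributes nothing, since $\langle[a,p],a\rangle=0$ pointwise. The third is bounded by a multiple of
\[
\int_C|q(x)|\,|B(x,x)|\lesssim\|q\|_2\big(\|e\|_2+g^{-1/2}\big),
\]
and $\|q\|_2$ is bounded by lemma \ref{l:disc}(a). This proves (b).

For (c), take $a=J^\xi_{N,j}$ in \eqref{eq:nablaJ}. The forms $a$ are uniformly bounded and converge locally, while $p$ and $q$ converge strongly. So the expression in parentheses converges strongly. By lemma \ref{l:disc}(c), the horizontal part of the bracket converges strongly to the harmonic form given by the same formulas on $\D$. Those formulas are bilinear in the two forms $\beta$ and commute with rotations of the disc. After summing over $j$, the limit is thus a rotation invariant harmonic $1$-form on $\D$. Such a form is zero.

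By \eqref{eq:vert} and lemma \ref{l:disc}(b), the vertical part tends to
\[
2\,\Gr_\infty\big(|du_{N,1}|^2+|du_{N,2}|^2\big)(0)\ [\xi,\xi'] .
\]
For harmonic $u$ we have $d^*d(u^2)=-2|du|^2$. So the function in parentheses is $d^*d$ applied to $(1-|z|^{2N})/2\pi N$, which lies in $L^2(\D)$. Its value at $0$ is $1/2\pi N$, which proves (c).
\end{proof}

\subsection{Sections of the adjoint bundle}
Let $\cV_y$ be the bundle on $X^s$ whose sections are the $K$-equivariant maps $s\colon R^s\to\fk\otimes\C$. Differentiation in horizontal directions is a unitary connection $\nabla$ on $\cV_y$. The derivative of $s$ along the vertical vector $\xi$ is $-[\xi,s]$.

\begin{prop}\label{p:landau}
For every $\Lambda$, all but finitely many members of the sequence satisfy
\[
\Lambda\|s\|_2^2\le\min\big(\|\nabla^{1,0}s\|_2^2,\ \|\nabla^{0,1}s\|_2^2\big)
\]
for all $y\in C$ and all smooth sections $s$ of $\cV_y$ with compact support in $U$.
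\end{prop}
\begin{proof}
Let $\xi,\xi'$ belong to an orthonormal basis of $\fk$. Put $\nu=[\xi,\xi']$, $J=J^\xi_{N,j}$ and $J'=J^{\xi'}_{N,j}$. Integrating by parts on $R^s$ and using lemma \ref{l:currents}(b),
\[
\int\big\langle[J,J']s,[\nu,s]\big\rangle=\int\big\langle Js,[\nu,J's]\big\rangle-\int\big\langle J's,[\nu,Js]\big\rangle+o(1)\|s\|_2\|\nabla s\|_2 .
\]
Sum over $j$. By lemma \ref{l:currents}(c) the left side becomes
\[
-\frac1{\pi N}\|[\nu,s]\|_2^2+o(1)\big(\|s\|_2^2+\|\nabla s\|_2^2\big).
\]
Now sum over $\xi$ and $\xi'$. The elements $\nu$ span $\fk$, and $\fk$ has no center. So there is $c>0$, depending only on $\fk$, such that for each fixed $N$
\[
\frac cN\|s\|_2^2\le\sum_{\xi,j}\|J^\xi_{N,j}s\|_2^2+o(1)\big(\|s\|_2^2+\|\nabla s\|_2^2\big).
\]
Fix $N_0$ and sum over $N\le N_0$. By lemma \ref{l:currents}(a) the fields involved are almost orthonormal. So, far enough along the sequence,
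\[
\Big(c\sum_{N\le N_0}\frac1N-1\Big)\|s\|_2^2\le2\|\nabla s\|_2^2 .
\]

It remains to compare the two halves of $\nabla s$. By \eqref{eq:vert}, the contraction of the curvature of $\cV_y$ with $\omega$ is a fixed multiple of $\ad\,\Gr\big(\sum_k[a_k\cdot*a_k]\big)(y)$. This tends to $0$ by lemma \ref{l:disc}(b),(d). The Bochner--Kodaira identity then gives $\|\nabla^{1,0}s\|_2^2-\|\nabla^{0,1}s\|_2^2=o(1)\|s\|_2^2$. As $N_0$ is arbitrary, the proposition follows.
\end{proof}

We pass to functions by evaluating their gradients at the points of $C$. Let $\Delta$ denote the Laplacian of $X^s$.

\begin{lemma}\label{l:grad}
For all real $f\in H^2_{loc}(X^s)$, with $\chi$ as in lemma \ref{l:cutoff},
\[
\int\chi^2|\nabla f|^2dV\le o(1)\int\big(\chi^2|\Delta f|^2+|\nabla\chi|^2|\nabla f|^2\big)dV,
\]
where $o(1)$ does not depend on $f$.
\end{lemma}
\begin{proof}
We may assume that $f$ is smooth. The tangent vectors of type $(0,1)$ on $X^s$ are the harmonic forms of type $(1,0)$ on $C$. Let $W$ be the $(0,1)$ part of the vector field $\chi\nabla f$; it is dual to the form $\chi\p f$. Evaluating $W$ on a unit $(1,0)$-vector at $y$ gives a section $s_y$ of $\cV_y$.

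Let $a$ be another harmonic $(1,0)$-form. Then $[a\wedge W]=[a\cdot W]=0$, so $D_aW$ is harmonic by \eqref{eq:var}. Hence $D_aW=\nabla_aW$, and $\nabla_as_y$ is the value of $\nabla_aW$ at $y$. Integrating proposition \ref{p:landau} over $y\in C$ gives
\[
\|\chi\p f\|_2^2\le o(1)\|\db(\chi\p f)\|_2^2 .
\]
By the K\"ahler identities, a compactly supported $(1,0)$-form $\alpha$ satisfies $\|\db\alpha\|_2^2=\|\p\alpha\|_2^2+\|\p^*\alpha\|_2^2$. For $\alpha=\chi\p f$ we have $|\p\alpha|\lesssim|\nabla\chi||\nabla f|$ and $|\p^*\alpha|\lesssim\chi|\Delta f|+|\nabla\chi||\nabla f|$, with absolute constants.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:gap}]
Choose for each member of the sequence a function $f$ with $\|f\|_\infty\le1$ and $\|\nabla f\|_2\le1$. We must show that $\Var(f)\to0$. The analytic set $X^s-X^0$ is removable, so $f\in H^1(X^s)$.

Fix $\tau>0$ and let $f_1\in H^1(X^s)$ minimize $\|\nabla f_1\|_2^2+\tau\|f_1-f\|_2^2$. Comparing with $f$, and with the truncation of $f_1$ to $[-1,1]$, gives
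\[
\|\nabla f_1\|_2\le1,\qquad\|f_1-f\|_2^2\le1/\tau,\qquad|f_1|\le1 .
\]
The Euler--Lagrange equation is
\[
\int\langle\nabla f_1,\nabla\varphi\rangle\,dV=\tau\int(f-f_1)\varphi\,dV\qquad\big(\varphi\in H^1(X^s)\big).
\]
In particular $|\Delta f_1|\le2\tau$, so $\int\chi^2|\nabla f_1|^2dV\to0$ by lemma \ref{l:grad}. Taking $\varphi=(1-\chi^2)f_1$ and using lemma \ref{l:cutoff},
\[
\int(1-\chi^2)|\nabla f_1|^2dV\le2\tau\,dV(\chi\ne1)+2\sup|\nabla\chi|\to0 .
\]
Thus $\|\nabla f_1\|_2\to0$.

Let $h$ be as in proposition \ref{p:ricci} and put $f_2=(1-|h|)_+f_1$. On the set $|h|\le1$ the density $d\mu/dV$ is bounded. So lemma \ref{l:horm} gives
\[
\Var_\mu(f_2)\lesssim\|\nabla f_1\|_2^2+\sup|\nabla h|^2\to0 .
\]
The same lemma gives $h\to0$ in $L^2(\mu)$, and hence $\Var_\mu(f_1)\to0$. Since $f_1$ is bounded and $\mu-dV\to0$ in total variation, $\Var(f_1)\to0$. Therefore $\limsup\Var(f)\le1/\tau$, and $\tau$ is arbitrary.
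\end{proof}

\section{Bundles on General Curves}\label{s:curves}
Theorem \ref{thm:crit}, proposition \ref{p:ricci} and theorem \ref{thm:gap} together give the following.

\begin{thm}\label{thm:sparse}
Let $G$ be simple and simply connected, and let $\zeta\in Z(K)$. For all but finitely many members of a sparse sequence of curves, the variety $X$ of section \ref{ss:prelim} is K-stable.
\end{thm}

It remains to find enough sparse curves.

\subsection{Existence of sparse curves}
In the sums below $\ell$ runs over the lengths of the primitive unoriented closed geodesics of $C$.

\begin{lemma}\label{l:selberg}
Let $0<\eta\le1$ and $s=1+\eta/3$. A sequence of curves is sparse if $\la_1(C)\ge\eta$, $\sys(C)\to\infty$ and $\sum\ell e^{-s\ell}$ is bounded.
\end{lemma}
\begin{proof}
The geometric side of the Selberg trace formula \cite[Ch.~9]{Buser} is
\[
\int_Ce_t=\frac{e^{-t/4}}{\sqrt{4\pi t}}\sum_\ell\sum_{m\ge1}\frac{\ell}{\sinh(m\ell/2)}\,e^{-m^2\ell^2/4t}.
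\]
We have $x^2/4t\ge(s-\frac12)x-(s-\frac12)^2t$ and $s(s-1)\le\eta/2$. Hence $\int_Ce_t\lesssim e^{\eta t/2}$ for $t\ge1$.

Now $\|e_t\|_2^2\le\sup e_t\cdot\int_Ce_t$. This tends to $0$ for fixed $t$. By \eqref{eq:decay} it is $O(e^{-\eta t/2})$ for $1\le t\le\eta^{-1}\log g$. For larger $t$, \eqref{eq:decay} gives $\|e_t\|_2\lesssim g^{-1/2}$. Since $Tg^{-1/2}\to0$, dominated convergence gives $\|e\|_2\to0$.
\end{proof}

\begin{prop}\label{p:WP}
There are constants $\eta,b>0$ with the following property, where $s=1+\eta/3$. For every $L$ and all $g$ sufficiently large in terms of $L$, the set
\[
\mathcal U_g(L)=\Big\{C\in\cM_g:\ \la_1(C)\ge\eta,\ \ \sys(C)\ge L,\ \ \sum\ell e^{-s\ell}\le b\Big\}
\]
has positive Weil--Petersson measure.
\end{prop}
\begin{proof}
We use three results on a Weil--Petersson random surface as $g\to\infty$.
\begin{itemize}
\item[(i)] With probability tending to $1$, $\la_1(C)\ge\eta:=1/500$ \cite{Mir}.
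\item[(ii)] On bounded intervals the lengths $\ell$ converge in distribution to a Poisson process of intensity $(\cosh x-1)\,dx/x$ \cite{MP}.
\item[(iii)] For all $\kappa,D>0$, the expected number of lengths $\ell\le x$ is $O_{\kappa,D}(e^{(1+\kappa)x})$ for $1\le x\le D\log g$. This is due to Wu and Xue \cite{WX}; it is also the leading order case of the expansion in \cite{AM}.
\end{itemize}
Let $b_0=\int_0^\infty(\cosh x-1)e^{-sx}dx$ and $b=2b_0+2$. We may assume $L\ge1$. Let $p>0$ be the probability that the Poisson process has no point in $[0,L]$. We split the sum into three ranges.

Fix $L'>L$. By (ii), independence on disjoint intervals and Markov's inequality, the event
\[
\sys(C)\ge L,\qquad\sum_{\ell\le L'}\ell e^{-s\ell}\le2b_0
\]
has probability at least $p/2-o(1)$.

Put $D=12/\eta$ and $\kappa=\eta/6$. By (iii), the sum over $L'<\ell\le D\log g$ has expectation at most $p/4$ when $L'$ is large, uniformly for large $g$. So this sum exceeds $1$ with probability at most $p/4$.

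A surface of systole at least $1$ has $O(ge^x)$ closed geodesics of length at most $x$ \cite[6.6.4]{Buser}. On such a surface the sum over $\ell>D\log g$ tends to $0$. Together with (i), this shows that $\mathcal U_g(L)$ has probability at least $p/4-o(1)$.
\end{proof}

There are also explicit sparse sequences.

\begin{prop}\label{p:shimura}
The principal congruence covers of growing prime level of a compact Shimura curve over $\Q$ form a sparse sequence.
\end{prop}
\begin{proof}
These curves satisfy $\sys(C)\ge\frac43\log g-O(1)$ \cite{BS}. They satisfy $\la_1(C)\ge\frac14-(\frac7{64})^2$ by \cite{KS} and the Jacquet--Langlands correspondence.

Let $1_r$ be the radial kernel equal to $1$ up to distance $r$ and $0$ beyond. Then $1_r\lesssim1_1*1_{r+2}*1_1$. On functions of mean zero on $C$, the operator with kernel $1_{r+2}$ has norm $O(e^{39r/64})$. It follows that
\[
\#\{\ga\in\Gamma:\mathrm{dist}(\tilde x,\ga\tilde x)\le r\}\lesssim e^r/g+e^{39r/64}.
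\]
The radial function $\int_0^{T+1}k_t\,dt$ is decreasing, is $O(e^{-r})$ for $r\ge1$, and has integral $T+1$ over $\D$. Summing over annuli of width $1$,
\[
e(x)\lesssim T/g+e^{-25\sys(C)/64}\lesssim g^{-25/48}.
\]
Hence $\|e\|_2\lesssim g^{-1/48}$.
\end{proof}

\subsection{The main theorem}\label{ss:main}
\begin{thm}\label{thm:main}
Let $G$ be a semisimple group and let $r\ge 2$. For all sufficiently large $g$ there is a dense Zariski open subset $\cM_g^\circ\subset\cM_g$ with the following properties.
\begin{itemize}
\item[(a)] For $C\in\cM^\circ_g$, every component of $M_G(C)$ is K-stable and has a K\"ahler--Einstein metric.
\item[(b)] The same is true of $SU_C(r,L)$ for every line bundle $L$.
\item[(c)] Each of these families defines a morphism from $\cM_g^\circ$ to a projective K-moduli space. For a family of curves over $\C((t))$ lying in $\cM_g^\circ$, the corresponding family of moduli spaces extends, after a finite base change, with a K-polystable Fano variety as special fiber. This special fiber is unique.
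\end{itemize}
\end{thm}
\begin{proof}
Consider first the variety $X$ of section \ref{ss:prelim}, for a simple simply connected group and a central element $\zeta$. There is an $L_0$ such that $X$ is K-stable for all $g$ and all $C\in\mathcal U_g(L_0)$. Otherwise lemma \ref{l:selberg} would give a sparse sequence contradicting theorem \ref{thm:sparse}. By proposition \ref{p:WP}, the set $\mathcal U_g(L_0)$ is Zariski dense in $\cM_g$ for all large $g$.

Over a smooth variety dominating $\cM_g$, the varieties $X$ form a projective family. After shrinking the base it is a $\Q$-Gorenstein family of Fano varieties. By density it still has a K-stable fiber. K-stability is a Zariski open condition in such families \cite{BL,LXZ}. So $X$ is K-stable for $C$ in a dense open subset of $\cM_g$. Let $\cM_g^\circ$ be the intersection of these subsets for $SL_r$, for the simple factors of the universal cover of $G$, and for all $\zeta$. This gives K-stability in (b).

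A component of $M_G(C)$ is the quotient of a product of varieties $X$ by the finite group $H^1(C,\pi_1(G))$, which acts freely in codimension $1$ \cite{Fal,BLS}. The product is K-stable by \cite{Zh}, and so the quotient is K-polystable by \cite{LZ}. A vector field on the quotient lifts to the product and therefore vanishes. So the quotient has finite automorphism group and is K-stable. K-stable Fano varieties have K\"ahler--Einstein metrics \cite{LXZ}. This proves (a) and (b).

Part (c) now follows from the existence, properness and projectivity of the K-moduli space, whose points are the isomorphism classes of K-polystable Fano varieties; see \cite{LXZ} and \cite[\S2]{XZ}.
\end{proof}

\begin{rmk}
The proof needs the systole to be large. If $C$ has a short geodesic, the trace of the holonomy around it is a function on $X$ of bounded energy which is far from constant. So theorem \ref{thm:gap} cannot be expected to hold for all curves, and the remaining curves need a different argument.
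\end{rmk}

\section*{Index of Notation}
\noindent
\begin{tabular}{@{}ll@{}}
$A_X(E)$, $S(E)$, $\sigma(E)$ & log discrepancy; mean and standard deviation of $Z$ (section 2.1)\\
$dV$, $\mu$ & the two probability measures of an admissible metric (section 2.1)\\
$R$, $R^s$, $X$, $X^s$, $X^0$ & framed and unframed moduli spaces (section 3.1)\\
$\Delta_A$, $D_a$ & Laplacian of a flat connection; derivative in $A$ (sections 3.1, 3.2)\\
$e_t$, $e$, $T$ & loop counting functions and the time $(\log g)^8$ (section 3.2)\\
$U$, $\chi$ & the connections far from reducible, and a cutoff (section 3.3)\\
$h$ & truncated Ricci potential (section 3.4)\\
$\Gr$, $P$ & Green operator and harmonic projection (section 4.1)\\
$J^\xi_{N,j}$, $\cV_y$ & currents and the adjoint bundle at $y$ (sections 4.2, 4.3)
\end{tabular}

\begin{thebibliography}{99}
\bibitem{AMW} A. Alekseev, E. Meinrenken and C. Woodward. Duistermaat--Heckman measures and moduli spaces of flat bundles over surfaces. {\em Geom. Funct. Anal.} 12, 2002.
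\bibitem{AM} N. Anantharaman and L. Monk. Friedman--Ramanujan functions in random hyperbolic geometry and application to spectral gaps I. arXiv:2304.02678.
\bibitem{AB} M. Atiyah and R. Bott. The Yang--Mills equations over Riemann surfaces. {\em Philos. Trans. Roy. Soc. London Ser. A} 308, 1983.
\bibitem{AHS} J. Avron, I. Herbst and B. Simon. Schr\"odinger operators with magnetic fields I. {\em Duke Math. J.} 45, 1978.
\bibitem{ADW} S. Axelrod, S. Della Pietra and E. Witten. Geometric quantization of Chern--Simons gauge theory. {\em J. Differential Geom.} 33, 1991.
\bibitem{Bal} V. Balaji. Torsors on semistable curves and degenerations. arXiv:1901.01529.
\bibitem{BLS} A. Beauville, Y. Laszlo and C. Sorger. The Picard group of the moduli of $G$-bundles on a curve. {\em Compositio Math.} 112, 1998.
\bibitem{Berman} R. Berman. K-polystability of $\Q$-Fano varieties admitting K\"ahler--Einstein metrics. {\em Invent. Math.} 203, 2016.
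\bibitem{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi. K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties. {\em J. Reine Angew. Math.} 751, 2019.
\bibitem{Bern} B. Berndtsson. A Brunn--Minkowski type inequality for Fano manifolds and some uniqueness theorems in K\"ahler geometry. {\em Invent. Math.} 200, 2015.
\bibitem{BL} H. Blum and Y. Liu. Openness of uniform K-stability in families of $\Q$-Fano varieties. {\em Ann. Sci. \'Ec. Norm. Sup\'er.} 55, 2022.
\bibitem{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi. Monge--Amp\`ere equations in big cohomology classes. {\em Acta Math.} 205, 2010.
\bibitem{Buser} P. Buser. {\em Geometry and Spectra of Compact Riemann Surfaces}. Birkh\"auser, 1992.
\bibitem{BS} P. Buser and P. Sarnak. On the period matrix of a Riemann surface of large genus. {\em Invent. Math.} 117, 1994.
\bibitem{CR} I. Cheltsov and J. Ross. K-stability of moduli spaces of rank-two bundles over curves. arXiv:2612.49442.
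\bibitem{DDL} T. Darvas, E. Di Nezza and C. H. Lu. Monotonicity of nonpluripolar products and complex Monge--Amp\`ere equations with prescribed singularity. {\em Anal. PDE} 11, 2018.
\bibitem{Dem} J.-P. Demailly. {\em Complex Analytic and Differential Geometry}. Online book, 2012.
\bibitem{Din} S. Dinew. An inequality for mixed Monge--Amp\`ere measures. {\em Math. Z.} 262, 2009.
\bibitem{Fal} G. Faltings. Stable $G$-bundles and projective connections. {\em J. Algebraic Geom.} 2, 1993.
\bibitem{Freed} D. Freed. The geometry of loop groups. {\em J. Differential Geom.} 28, 1988.
\bibitem{Fuj} K. Fujita. A valuative criterion for uniform K-stability of $\Q$-Fano varieties. {\em J. Reine Angew. Math.} 751, 2019.
\bibitem{GPS} B. Guo, D. H. Phong and J. Sturm. K\"ahler--Einstein metrics and eigenvalue gaps. arXiv:2001.05794.
\bibitem{Kel} J. Keller. {\em The Birational Geometry of K-Moduli Spaces}. PhD thesis, University of California, San Diego, 2024.
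\bibitem{KS} H. Kim and P. Sarnak. Refined estimates towards the Ramanujan and Selberg conjectures. Appendix 2 to H. Kim, {\em J. Amer. Math. Soc.} 16, 2003.
\bibitem{KN} S. Kumar and M. S. Narasimhan. Picard group of the moduli spaces of $G$-bundles. {\em Math. Ann.} 308, 1997.
\bibitem{LM} R. Lazarsfeld and M. Musta\c t\u a. Convex bodies associated to linear series. {\em Ann. Sci. \'Ec. Norm. Sup\'er.} 42, 2009.
\bibitem{Li} C. Li. K-semistability is equivariant volume minimization. {\em Duke Math. J.} 166, 2017.
\bibitem{LXZ} Y. Liu, C. Xu and Z. Zhuang. Finite generation for valuations computing stability thresholds and applications to K-stability. {\em Ann. of Math.} 196, 2022.
\bibitem{LZ} Y. Liu and Z. Zhu. Equivariant K-stability under finite group action. {\em Internat. J. Math.} 33, 2022.
\bibitem{LV} L. Lov\'asz and S. Vempala. The geometry of logconcave functions and sampling algorithms. {\em Random Structures Algorithms} 30, 2007.
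\bibitem{Mir} M. Mirzakhani. Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus. {\em J. Differential Geom.} 94, 2013.
\bibitem{MP} M. Mirzakhani and B. Petri. Lengths of closed geodesics on random surfaces of large genus. {\em Comment. Math. Helv.} 94, 2019.
\bibitem{Naud} F. Naud. Determinants of Laplacians on random hyperbolic surfaces. {\em J. Anal. Math.} 151, 2023.
\bibitem{Qui} D. Quillen. Determinants of Cauchy--Riemann operators over a Riemann surface. {\em Funct. Anal. Appl.} 19, 1985.
\bibitem{Ram} A. Ramanathan. Moduli for principal bundles over algebraic curves I, II. {\em Proc. Indian Acad. Sci. Math. Sci.} 106, 1996.
\bibitem{RWN} J. Ross and D. Witt Nystr\"om. Analytic test configurations and geodesic rays. {\em J. Symplectic Geom.} 12, 2014.
\bibitem{So1} P. Solis. A wonderful embedding of the loop group. arXiv:1208.1590.
\bibitem{So2} P. Solis. A complete degeneration of the moduli of $G$-bundles on a curve. arXiv:1311.6847.
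\bibitem{Wit} E. Witten. On quantum gauge theories in two dimensions. {\em Comm. Math. Phys.} 141, 1991.
\bibitem{WX} Y. Wu and Y. Xue. Random hyperbolic surfaces of large genus have first eigenvalues greater than $\frac3{16}-\epsilon$. {\em Geom. Funct. Anal.} 32, 2022.
\bibitem{XZ} C. Xu and Z. Zhuang. Open problems in K-stability of Fano varieties. arXiv:2601.15576.
\bibitem{Zh} Z. Zhuang. Product theorem for K-stability. {\em Adv. Math.} 371, 2020.
\bibitem{ZT} P. Zograf and L. Takhtadzhyan. On the geometry of moduli spaces of vector bundles over a Riemann surface. {\em Math. USSR-Izv.} 35, 1990.
\end{thebibliography}

\end{document}
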